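# Infinite irreducible subalgebras of $\mathrm{gc}_N$ are classical

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Boyallian, Kac and Liberati that every infinite irreducible subalgebra of the Lie conformal algebra $\mathrm{gc}_N$ is conjugate to $\mathrm{gc}_{N,P}$, $\mathrm{oc}_{N,P}$ or $\mathrm{spc}_{N,P}$. We prove the corresponding theorem, and an associative Burnside theorem, for pseudoalgebras over $U(\mathfrak d)$, where $\mathfrak d$ is any finite-dimensional Lie algebra. We deduce a classification of the infinite simple Lie pseudoalgebras with a nontrivial finite module, and of their finite irreducible modules.

## 1. Introduction

The field $\Bbbk$ is algebraically closed of characteristic zero. Identify $\mathrm{Cend}_N$ with $\mathrm{Mat}_N\Bbbk[x,y]$, acting on $\Bbbk[x]^N$ by
$$(A_\lambda u)(x)=A(x,x+\lambda)\,u(x+\lambda),\qquad \partial A=(x-y)A .$$
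Its commutator algebra is $\mathrm{gc}_N$. Put $A^*(x,y)=A(-y,-x)^T$. For $P\in \mathrm{Mat}_N\Bbbk[y]$ with $\det P\neq0$, define
$$\begin{aligned}
\mathrm{gc}_{N,P}&=\{A(x,y)P(y)\},\\
\mathrm{oc}_{N,P}&=\{A(x,y)P(y): A^*=-A\} &&\text{if } P(-y)^T=P(y),\\
\mathrm{spc}_{N,P}&=\{A(x,y)P(y): A^*=A\} &&\text{if } P(-y)^T=-P(y).
\end{aligned}$$

### Previous results

The finite irreducible subalgebras of $\mathrm{gc}_N$ were classified by D'Andrea and Kac [DK]. Boyallian, Kac and Liberati called the infinite case, for $\mathrm{Cend}_N$ and $\mathrm{gc}_N$, "one of the most urgent open problems of the theory of conformal algebras". They conjectured that, up to conjugacy, the three families above are the only infinite irreducible subalgebras of $\mathrm{gc}_N$ [BKL, Conjecture 6.20].

Kolesnikov [Ko1] solved the associative problem and left the Lie problem open. The Lie conjecture was known for subalgebras normalized by the $\mathrm{sl}_2$-part of a Virasoro element (De Sole and Kac [DSK]), and for simple subalgebras containing $\mathrm{Cur}\,\mathrm{sl}_2$ (Zelmanov [Z]). It is still listed as a conjecture in [SX, §6]. In several variables, both the associative and the Lie problem are posed as open in [Ko2, §5].

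### New results

**Theorem A.** *Let $L\subset\mathrm{gc}_N$ be an infinite subalgebra acting irreducibly on $\Bbbk[x]^N$. For some $c\in\Bbbk$, the automorphism $A(x,y)\mapsto A(x+c,y+c)$ maps $L$ onto one of $\mathrm{gc}_{N,P}$, $\mathrm{oc}_{N,P}$, $\mathrm{spc}_{N,P}$.*

More generally, let $H=U(\mathfrak d)$ with $\dim\mathfrak d<\infty$, and consider $H$-pseudoalgebras in the sense of [BDK]. Conformal algebras are the case $\dim \mathfrak d=1$. *Finite* means finitely generated over $H$. A module is *irreducible* if the action is nonzero and there is no proper nonzero invariant $H$-submodule.

Let $\mathfrak k\subset\mathfrak d$ be a subalgebra and $K=U(\mathfrak k)$. Let $U,U'$ be finite $K$-modules with a nondegenerate $K$-valued pairing. Then
$$\mathcal A(U,U')=H\otimes_K(U\otimes U')$$
is an associative pseudoalgebra. It acts on $M(U,\Pi)=H\otimes_K(U\otimes\Pi)$ for every finite-dimensional $\mathfrak k$-module $\Pi$.

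For $\mathfrak k\ne0$, we call the following Lie pseudoalgebras *classical*:

- the commutator algebra of $\mathcal A(U,U')$;
- $H\otimes_K\Lambda^2U$, when $U'=U$ and the pairing is Hermitian;
- $H\otimes_K S^2U$, when $U'=U$ and the pairing is skew-Hermitian.

Precise definitions are in §3.

**Theorem B.** *Let $Z$ be a finite $H$-module and $L\subset\mathrm{gc}\,Z$ an infinite irreducible subalgebra. Then $(L,Z)\cong(G,M(U,\Pi))$, with $G$ classical and $\Pi$ irreducible. Conversely, every classical $G$ is infinite and simple, and acts irreducibly on these modules.*

**Theorem C.** *The pairs $(R,Z)$, with $Z$ finite and $R\subset\mathrm{Cend}\,Z$ an irreducible associative subalgebra, are up to isomorphism exactly the pairs $(\mathcal A(U,U'),M(U,\Pi))$ with $\Pi$ irreducible. Here $\mathfrak k=0$ is allowed.*

For $\dim\mathfrak d=1$, Theorem C is the main theorem of [Ko1].

**Theorem D.** *A Lie pseudoalgebra $L$ with a faithful finite module has a largest solvable ideal $\operatorname{Rad}L$. The quotient $L/\operatorname{Rad}L$ is the direct sum of a finite semisimple pseudoalgebra and finitely many classical ones. In particular, a simple Lie pseudoalgebra with a nontrivial finite module is finite or classical.*

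The finite simple ones are classified in [DK, BDK], so this completes the list.

**Theorem E.** *Every finite irreducible module over a classical Lie pseudoalgebra is isomorphic to some $M(U,\Pi)$ or $M(U',\Pi)$.*

Theorem E was known for $\mathrm{gc}_N$ (Kac, Radul and Wakimoto) and for certain subalgebras containing a Virasoro element; see [BKL2] and the references in [SX].

### Method

The adjoint module of $L$ lies in a tensor product $V\otimes W$ of two finite modules. Using locality, we show that every $L$-submodule of $V\otimes W$ is stable under many operators that act on the two factors independently (Lemma 5.1). On an infinite submodule, these operators produce every generator of a classical algebra (Lemma 5.2). A reader interested only in Theorem A can replace §4 by [Ko1].

## 2. Pseudolinear maps as tensors

This section puts the definitions of [BDK, §§9–10] in the form we need. Unadorned tensor products are over $\Bbbk$ and carry the diagonal $H$-action.

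### Notation

The algebra $H$ is a Noetherian domain, filtered by degree. Write $\Delta h=h_{(1)}\otimes h_{(2)}$, and let $\bar h$ denote the antipode of $h$. Let $\{h_\alpha\}$ be a divided-power PBW basis.

The dual algebra is $X=H^*=\Bbbk[[t_1,\dots,t_n]]$, with $t^\alpha$ dual to $h_\alpha$. If $\mathfrak m$ is its maximal ideal, then $\mathfrak m^p$ is the annihilator of the elements of degree $<p$. For $f\in X$ and $g,h\in H$, put
$$(h\cdot f)(g)=f(gh),\qquad (f\cdot h)(g)=f(hg),\qquad f\rightharpoonup h=f(h_{(1)})h_{(2)} .$$
In the first two actions $\mathfrak d$ acts by derivations. The third makes $H$ an $X$-module, and
$$f\rightharpoonup h=f(h)\qquad\text{if } f\in\mathfrak m^p,\ \deg h\le p. \tag{1}$$

### Pseudolinear maps

Let $V$ be a finite $H$-module. An element $a\in\mathrm{Cend}\,V$ is a family of *operators* $a_f\in\mathrm{End}_\Bbbk V$, linear in $f\in X$. Each vector must be killed by all $a_f$ with $f$ in some power of $\mathfrak m$, and
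$$[a_f,\xi]=a_{f\cdot\xi}\quad(\xi\in\mathfrak d),\qquad\text{equivalently}\qquad a_fh=h_{(2)}a_{f\cdot h_{(1)}}. \tag{2}$$
The $H$-module structure is $(ha)_f=a_{\bar h\cdot f}$. For conformal algebras, $a_\lambda=a_{e^{\lambda t}}$ and $f\rightharpoonup h=f(d/dx)h$.

Let $V^*=\mathrm{Hom}_H(V,H)$. Write $\langle w,v\rangle=w(v)$, and make $V^*$ a left $H$-module by
$$\langle hw,gv\rangle=g\langle w,v\rangle\bar h. \tag{3}$$
It is finite because $H$ is Noetherian.

Condition (2) says that $u\mapsto\sum h_\alpha\otimes a_{t^\alpha}u$ is an $H$-linear map $V\to H\otimes V$. The target is free on $1\otimes V$. Therefore
$$\mathrm{Cend}\,V=V\otimes V^*,\qquad (v\otimes w)_f\,u=(f\rightharpoonup\langle w,u\rangle)\,v. \tag{4}$$
This is an identification of $H$-modules. We will often use the following consequence of (1).

**Lowering.** Let $a=\sum v_i\otimes w_i$, and suppose the $\langle w_i,u\rangle$ are not all zero and have maximal degree $p$. For $f\in\mathfrak m^p$,
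$$a_fu=\sum f(\langle w_i,u\rangle)\,v_i ,$$
and $f$ can be chosen so that these scalar coefficients are not all zero.

The products in $\mathrm{Cend}\,V$ are $a_{(f)}b=(a_f\otimes1)b$. They are related to composition by
$$a_fb_g=\sum_\alpha\big(a_{(t^\alpha)}b\big)_{(h_\alpha\cdot f)g}, \tag{5}$$
$$(a_{(f)}b)_g=\sum_\alpha a_{f\cdot\bar h_\alpha}\,b_{t^\alpha g}. \tag{6}$$
Both follow from (2) and (4) on taking $b=v\otimes w$. The sum (5) is finite, and (6) is finite on each vector.

### Dual pairs

A *dual pair* $(V,W)$ consists of nonzero finite modules and a pairing $W\times V\to H$ that satisfies (3) and has zero kernel on both sides. Then $V\otimes W$ is a subalgebra of $\mathrm{Cend}\,V$.

The *opposite pairing* $\langle v,w\rangle=\overline{\langle w,v\rangle}$ makes $(W,V)$ a dual pair. For $a\in V\otimes W$, let $a^t\in W\otimes V\subset\mathrm{Cend}\,W$ be the flipped tensor, acting through the opposite pairing.

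The products opposite to $a_{(f)}b$ are $(1\otimes a^t_f)b$. To check this, use the notation of [BDK], in which $a*b=\sum(\bar h_\alpha\otimes1)\otimes_H a_{(t^\alpha)}b$. For $a=v\otimes w$, $b=v'\otimes w'$ and $q=\langle w',v\rangle$, the transpose of $b*a$ is
$$(1\otimes\bar q_{(1)})\otimes_H(q_{(2)}v'\otimes w)=(q_{(1)}\otimes1)\otimes_H(v'\otimes\bar q_{(2)}w).$$
In conformal notation this says $b_{-\lambda-\partial}a=(1\otimes a^t_\lambda)b$. Thus $a\mapsto a^t$ is an anti-isomorphism, and the Lie bracket on $V\otimes W$ is
$$[a_{(f)}b]=(a_f\otimes1-1\otimes a^t_f)\,b. \tag{7}$$

### Induction

Let $\mathfrak k\subset\mathfrak d$ be a subalgebra, $K=U(\mathfrak k)$, and $\operatorname{Ind}Y=H\otimes_KY$. Let $\xi^\alpha$ run over the ordered monomials in a basis $\xi_1,\xi_2,\dots$ of a complement to $\mathfrak k$. Then
$$H=\bigoplus\xi^\alpha K=\bigoplus K\,\overline{\xi^\alpha}.$$
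For a finite $K$-module $Y$, this gives $(\operatorname{Ind}Y)^*=\operatorname{Ind}(Y^*)$, where $Y^*=\mathrm{Hom}_K(Y,K)$. Put $V=\operatorname{Ind}Y$. The tensor identity $V\otimes\operatorname{Ind}(Y^*)=\operatorname{Ind}(V\otimes Y^*)$ yields
$$\mathrm{Cend}\,V=\bigoplus_\alpha\xi^\alpha\,(V\otimes Y^*). \tag{8}$$

Hence $HC\cong\operatorname{Ind}C$ for every $K$-submodule $C\subset Y\otimes Y^*=\mathrm{Cend}_KY$. For $b\in C$, the operator $b_f$ preserves $Y$ and acts there as $b_{f|_K}$. If $C$ is a subalgebra, then by (2) so is $HC$. It is the current pseudoalgebra of $C$, and it depends only on the $K$-pseudoalgebra $C$.

## 3. The classical algebras

Fix $\mathfrak k\subset\mathfrak d$ and a dual pair $(U,U')$ over $K$. Put $V=\operatorname{Ind}U$ and $W=\operatorname{Ind}U'$. Generators of $U'$ embed $U$ in some $K^N$, and hence embed $V$ in $H^N$. By symmetry, $(V,W)$ is a dual pair. Define
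$$\mathcal A(U,U')=H(U\otimes U')\subset V\otimes W .$$

For a nonzero finite-dimensional $\mathfrak k$-module $\Pi$, the rule $b_f\mapsto b_f\otimes1$ embeds $\mathrm{Cend}_KU$ in $\mathrm{Cend}_K(U\otimes\Pi)$. It is a homomorphism by (6). So $\mathcal A(U,U')$ acts faithfully on $M(U,\Pi)=\operatorname{Ind}(U\otimes\Pi)$. Its commutator algebra also acts on $M(U',\Pi)$, through $a\mapsto-a^t$.

For $\mathfrak k\neq0$, the **classical** algebras are $G=H(U\diamond U')$ in the following two cases.

* *Linear case.* Here $v\diamond w=v\otimes w$.
* *Self-dual case.* Here $U'=U$, and the pairing $B$ satisfies $B(u,v)=\varepsilon\overline{B(v,u)}$ with $\varepsilon=\pm1$. We set $v\diamond w=v\otimes w-\varepsilon\, w\otimes v$.

In the self-dual case, let $\tau$ be the flip of $V\otimes V$. Then $G=\{a\in\mathcal A(U,U):\tau a=-\varepsilon a\}$. The opposite pairing is $\varepsilon B$, so $a^t_f=-a_f$ for $a\in G$. By (7), $G$ is a Lie subalgebra.

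For a set $C$ of pseudolinear maps, let $S(C)$ be the unital algebra generated by their operators.

**Lemma 3.1.** *Let $Z$ be finite, and suppose the operators of $C\subset\mathrm{Cend}\,Z$ have zero common kernel. Put $S=S(C)$.*

1. *Some finite-dimensional space $E$, spanned by first tensor factors of elements of $C$, meets every nonzero $S$-submodule of $Z$ nontrivially.*
2. *Every nonzero $S$-submodule contains a simple one, and the socle of $Z$ has finite length.*
3. *Every simple $S$-submodule has endomorphism ring $\Bbbk$.*

*Proof.* The second tensor factors of elements of $C$ have no common zero in $Z\setminus0$, and they generate a finite submodule of $Z^*$. So we can choose finitely many $a^j=\sum_iv_{ij}\otimes w_{ij}\in C$, with the $v_{ij}$ independent for each $j$, such that the $w_{ij}$ embed $Z$ in a free module. By lowering, $E=\operatorname{span}\{v_{ij}\}$ satisfies part 1.

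Inside a given nonzero submodule, choose a nonzero submodule $N$ with $\dim(N\cap E)$ minimal. Then $S\cdot(N\cap E)$ is simple. A direct sum of nonzero submodules has at most $\dim E$ summands. This proves part 2.

By lowering, the common kernel of the $a^j_f$ with $f\in\mathfrak m^{p+1}$ is
$$Z_p=\{u:\deg\langle w_{ij},u\rangle\le p\text{ for all }i,j\}.$$
These spaces are finite-dimensional and exhaust $Z$. An endomorphism of a simple submodule $N$ preserves each $N\cap Z_p$. It therefore has an eigenvalue, and so is scalar. ∎

We use a standard consequence of the density theorem. If $N$ is a simple $S$-module with $\mathrm{End}_SN=\Bbbk$, and $T$ is a vector space, then the submodules of $N\otimes T$ are the spaces $N\otimes T_1$. Its endomorphisms are the elements of $1\otimes\mathrm{End}\,T$.

**Proposition 3.2.** *Let $C$ be $\mathcal A(U,U')$ or a classical algebra $G$.*

1. *$U$ is the smallest nonzero $S(C)$-submodule of $V$, and $\mathrm{End}_{S(C)}U=\Bbbk$.*
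2. *$C$ acts irreducibly on $M(U,\Pi)$ if $\Pi$ is irreducible.*
3. *$C$ is simple, and $G$ is infinite.*

*Proof.* We first prove the following statement for $\mathfrak k\neq0$.

$(*)$ *Let $0\ne E\subset V$ and $E'\subset W$ be finite-dimensional. There is a nonzero linear form $c$ on $E$ with the following property. For every $v\in U$ there are $w\in U'$ and $f\in X$ such that $(v\otimes w)_f|_E=c(\cdot)v$ and $(v\otimes w)^t_fE'=0$.*

Choose $w_0\in U'$ with $\langle w_0,E\rangle\neq0$, and let $q$ be the maximal degree in this space. Choose a linear form $\ell$ on $\mathrm{Sym}^q\mathfrak d$ such that
$$c(u)=\ell(\text{degree-}q\text{ symbol of }\langle w_0,u\rangle)$$
is nonzero on $E$. Take $0\neq\xi\in\mathfrak k$ and $w=(-\xi)^mw_0$, so that $\langle w,u\rangle=\langle w_0,u\rangle\xi^m$. Choose $f\in\mathfrak m^{q+m}$ whose induced form on $\mathrm{Sym}^{q+m}\mathfrak d$ extends $z\xi^m\mapsto\ell(z)$. By (1), these choices work once $m$ exceeds all degrees in $\langle v,E'\rangle$.

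In the self-dual case $(v\diamond w)_f=(v\otimes w)_f-(v\otimes w)^t_f$, and we always take $E'=E$.

*Parts 1 and 2.* Any $0\neq u\in U$ can be sent to any $v\in U$ by an operator of $C$. For $G$ this follows from $(*)$, and for $\mathcal A(U,U')$ from lowering. So $U$ is simple.

In particular, the operators have zero common kernel on $Y=U\otimes\Pi$. The $H$-generators of $C$ lie in $Y\otimes Y^*$. Finitely many of their second factors embed $Y$ in a free $K$-module, and hence embed $\operatorname{Ind}Y$ in a free $H$-module. By Lemma 3.1, $\mathrm{End}_{S(C)}U=\Bbbk$, and every nonzero $S(C)$-submodule $N$ of $M(U,\Pi)$ meets $Y$.

For $\Pi=\Bbbk$ this gives part 1. In general $N\cap Y=U\otimes\Pi_1$. If $N$ is $H$-stable, then $\Pi_1$ is $\mathfrak k$-stable, which gives part 2.

*$G$ is infinite.* If $G$ were finite, the vectors $a_fu$, for fixed $u$, would span a finite-dimensional space. For $0\ne u\in U$ they include all of $U$, which is infinite-dimensional because $\mathfrak k\ne0$.

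*$\mathcal A(U,U')$ is simple.* An ideal is stable under $(v\otimes w_0)_f\otimes1$ and $1\otimes(w\otimes v_0)_g$, for $v,v_0\in U$ and $w,w_0\in U'$. Lowering in each factor sends any nonzero element to any prescribed $v\otimes w$.

*$G$ is simple.* Let $b\neq0$ lie in an ideal $I$. Take $E,E'$ minimal with $b\in E\otimes E'$, and take $c$ from $(*)$. Then $w'=(c\otimes1)b\ne0$. By $(*)$ and (7), $v\diamond w'\in I$ for all $v\in U$. In particular $G$ is not abelian.

So the space $\{w'\in W:U\diamond w'\subset I\}$ is nonzero. It is stable under all $a^t_f$ with $a\in G$, because
$$[a_{(f)}(v\diamond w')]=a_fv\diamond w'-v\diamond a^t_fw' .$$
By part 1 for the transposed algebra, it contains $U'$. Hence $I=G$. ∎

**Twisting.** Let $c$ be a character of $\mathfrak k$, and let $\kappa$ be the automorphism of $K$ with $\kappa(\xi)=\xi-c(\xi)$. Replace the action of $\xi$ by $\xi+c(\xi)$ on $U$, and by $\xi-c(\xi)$ on $U'$ and $\Pi$. Replace the pairing by $\kappa\circ\langle\,,\rangle$. The result is again a dual pair.

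The $K$-modules $U\otimes U'$ and $U\otimes\Pi$ do not change. Since $\kappa$ commutes with every map $h\mapsto f\rightharpoonup h$, the operators $b_f$ on $U$ and $b^t_f$ on $U'$ do not change either. So twisting leaves $\mathcal A(U,U')$, its transpose, and the module $M(U,\Pi)$ unchanged.

## 4. Proof of Theorem C

One direction is Proposition 3.2. For the other, let $R\subset\mathrm{Cend}\,Z$ be irreducible and put $S=S(R)$. By (2), $[S,\mathfrak d]\subset S$. The common kernel of the operators of $R$ is an $H$-submodule, so it is zero and Lemma 3.1 applies.

Let $U\subset Z$ be a simple $S$-submodule. The spaces $H_{\le p}U$ are $S$-submodules that exhaust $Z$, and their successive quotients are sums of copies of $U$. So the socle of $Z$ is $Y=U\otimes\Pi$, with $\Pi$ a finite-dimensional vector space. Put
$$\mathfrak k=\{\xi\in\mathfrak d:\xi Y\subset Y\}.$$

An *$(S,\mathfrak k)$-module* is a space with actions of $S$ and $\mathfrak k$ in which the commutator of $s$ and $\xi$ acts as the element $[s,\xi]\in S$. Induction turns it into an $(S,\mathfrak d)$-module. The next lemma is Blattner's argument [Bl]; see also [Di, §5.3].

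**Lemma 4.1.** *Let $M$ be an $(S,\mathfrak k)$-module that is a sum of copies of $U$ over $S$. Every nonzero $S$-submodule of $\operatorname{Ind}M$ meets $M$ nontrivially. Every $(S,\mathfrak d)$-submodule $N$ equals $\operatorname{Ind}(N\cap M)$.*

*Proof.* Put $M_p=\bigoplus_{|\alpha|\le p}\xi^\alpha\otimes M$. Modulo $M_{|\alpha|-2}$,
$$s(\xi^\alpha\otimes m)\equiv\xi^\alpha\otimes sm+\sum_i\alpha_i\,\xi^{\alpha-e_i}\otimes[s,\xi_i]m .$$
Let $N\ne0$ be an $S$-submodule, and let $p$ be minimal with $N\cap M_p\neq0$. Suppose $p\ge1$.

The module $N\cap M_p$ embeds in $M_p/M_{p-1}$, so it contains a copy of $U$. Write the embedding as $u\mapsto\sum\xi^\alpha\otimes\varphi_\alpha(u)$. The $\varphi_\alpha$ with $|\alpha|=p$ are $S$-linear and not all zero. For $|\beta|=p-1$,
$$\varphi_\beta s-s\varphi_\beta=\sum_i(\beta_i+1)[s,\xi_i]\,\varphi_{\beta+e_i}.$$

Choose $\beta$ and an $S$-linear map $\rho:M\to U$ such that the scalars $c_i=\rho\varphi_{\beta+e_i}$ are not all zero. Put $\psi=\rho\varphi_\beta$ and $\xi=\sum(\beta_i+1)c_i\xi_i$. Then $\xi\notin\mathfrak k$, and $\psi s-s\psi=[s,\xi]$ on $U$.

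It follows that for every $e\in\mathrm{Hom}_S(U,Z)$, the map $\xi e+e\psi$ is $S$-linear. Its image lies in $Y$, so $\xi e(U)\subset Y$. Thus $\xi Y\subset Y$, a contradiction.

For the second assertion, apply the first to $N/\operatorname{Ind}(N\cap M)\subset\operatorname{Ind}(M/(N\cap M))$. ∎

By the lemma, $\operatorname{Ind}Y\to Z$ is injective. It is surjective by irreducibility. So $Z=\operatorname{Ind}Y$, and $Y$ is finite over $K$ because $H$ is free over $K$.

**$R$ is a current algebra.** By (8), write $a\in R$ as $\sum\xi^\alpha a^\alpha$ with $a^\alpha\in Z\otimes Y^*$. Then
$$a_f=\sum_\alpha a^\alpha_{\overline{\xi^\alpha}\cdot f}.$$
On $Y$, the operator $a^\alpha_g$ depends only on $g|_K$. Since $H=\bigoplus K\overline{\xi^\alpha}$, the restrictions $(\overline{\xi^\alpha}\cdot f)|_K$ can be prescribed independently. Hence every $a^\alpha_g$ maps $Y$ into $Y$.

This forces $a^\alpha\in Y\otimes Y^*$. Otherwise, write $a^\alpha\equiv\sum v_i\otimes w_i$ modulo $Y\otimes Y^*$, with the $v_i$ independent modulo $Y$ and $w_i\ne0$. Lowering would give $u\in Y$ and $g$ with $a^\alpha_gu\notin Y$.

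So $R\subset HM=\operatorname{Ind}M$, where $M=Y\otimes Y^*$. Let $S$ act on the first factor and $\mathfrak d$ diagonally. Being a subalgebra, $R$ is an $(S,\mathfrak d)$-submodule. Lemma 4.1 gives $R=HR'$, where $R'=R\cap M$ is a subalgebra of $\mathrm{Cend}_KY$. The operators of $R'$ and of $R$ span the same space.

**Splitting off $\Pi$.** For $\xi\in\mathfrak k$ acting on $U\otimes\Pi$, let $\xi_U$ be its partial trace over $\Pi$, divided by $\dim\Pi$. Then $[s,\xi_U]=[s,\xi]$ on $U$, so $\xi-\xi_U\otimes1$ commutes with $S$. Hence
$$\xi=\xi_U\otimes1+1\otimes\xi_\Pi,\qquad\operatorname{tr}\xi_\Pi=0 .$$
Such a decomposition is unique, so it makes $U$ and $\Pi$ into $\mathfrak k$-modules. The module $U$ is finite because $Y$ is. The module $\Pi$ is irreducible because $Z$ is.

The operators of $R'$ act only on the factor $U$, where they satisfy (2). So $R'$ is a subalgebra of $\mathrm{Cend}_KU=U\otimes U^*$. It is stable under its own left multiplications, hence under $S\otimes1$. Therefore $R'=U\otimes U'$ for a subspace $U'\subset U^*$.

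This subspace is $K$-stable because $R'$ is. The pairing is nondegenerate because the operators have zero common kernel. Thus $R=\mathcal A(U,U')$ and $Z=M(U,\Pi)$. ∎

## 5. Two lemmas on tensor products

Let $X_k=(H^{\otimes k})^*$, the power series ring in $k$ copies $t^{(1)},\dots,t^{(k)}$ of the variables. Let $J_{ij}$ be the ideal generated by the differences $t^{(i)}_\nu-t^{(j)}_\nu$. Write $J=J_{12}\subset X_2$. This is the kernel of the multiplication map $X_2\to X$.

On a fixed vector, an expression such as $a_fb_g$ or $a_f\otimes b_g$ depends only on finitely many Taylor coefficients of $f$ and $g$. It therefore extends from $f\otimes g$ to all of $X_2$. The same holds with three arguments. We write $(a\otimes b)(F)$ for the extension of $a_f\otimes b_g$.

The sum (5) is finite, and each $h_\alpha$ acts on $X$ as a differential operator. This gives:

**Locality.** *For $a,b\in\mathrm{Cend}\,Z$, the map $f\otimes g\mapsto a_fb_g$ vanishes on $J^m$ for large $m$.*

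For $a,r,s\in\mathrm{Cend}\,Z$, define operators on $Z\otimes Z$ by
$$D_a(f)=a_f\otimes1+1\otimes a_f,\qquad \Omega_{r,s}(f\otimes g)=r_f\otimes s_g+s_g\otimes r_f .$$

**Lemma 5.1 (separation).** *Let $Z$ be finite, let $L\subset\mathrm{Cend}\,Z$ be an $H$-submodule, and let $R$ be the associative subalgebra it generates. Let $M\subset Z\otimes Z$ be a subspace stable under all $D_a(f)$ with $a\in L$. Then for any $r,s\in R$ there is $m$ such that*
$$\Omega_{r,s}(F)\,M\subset M\qquad\text{for all }F\in J^m .$$

*Proof.* Call $(r,s)$ *good* if such an $m$ exists. Goodness is symmetric and is preserved by linear combinations in each argument.

For $a,b\in L$,
$$D_a(f)D_b(g)=\Omega_{a,b}(f\otimes g)+a_fb_g\otimes1+1\otimes a_fb_g .$$
By locality the last two terms vanish on some $J^m$, so $(a,b)$ is good. This cancellation is the one behind the differentiators of Billig and Futorny [BF].

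Now let $(r,s)$ be good and $a\in L$. Write $D_a(f)\,\Omega_{r,s}(g\otimes e)=(T_1+T_2)(f\otimes g\otimes e)$, where
$$T_1=a_fr_g\otimes s_e+s_e\otimes a_fr_g,\qquad T_2=r_g\otimes a_fs_e+a_fs_e\otimes r_g .$$
For large $m$, locality and the hypothesis give three facts:

* $T_1$ vanishes on $J_{12}^m$;
* $T_2$ vanishes on $J_{13}^m$;
* $(T_1+T_2)(F)$ preserves $M$ for $F\in J_{23}^m$.

Hence $T_1(F)$ preserves $M$ for $F\in J_{12}^m+J_{13}^mJ_{23}^m$. This ideal contains $J_{23}^{3m}$, because $J_{23}\subset J_{12}+J_{13}$. By (6),
$$\Omega_{a_{(f)}r,\,s}(F)=T_1\big(\Phi\,(1\otimes F)\big),\qquad \Phi=\sum_\alpha(f\cdot\bar h_\alpha)\otimes t^\alpha\otimes1\in X_3 .$$
So $(a_{(f)}r,s)$ is good.

The smallest subspace containing $L$ and stable under left multiplication by $L$ is $H$-stable by (2), and is a subalgebra by (6). It is therefore $R$. Induction in the first argument, symmetry, and a second induction show that all pairs are good. ∎

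Now let $(V,W)$ be induced from $(U,U')$ as in §3.

**Lemma 5.2 (extraction).** *Let $M\subset V\otimes W$ be an infinite $H$-submodule. There are $w_0\in U'$ and $v_0\in U$ with the following property. For every $m$ there are $b\in M$ and $F\in J^m$ such that*
$$\big((v\otimes w_0)\otimes(w\otimes v_0)\big)(F)\,b=v\otimes w\qquad\text{for all }v\in U,\ w\in U'.$$
*Here $v\otimes w_0$ acts on $V$, and $w\otimes v_0$ acts on $W$.*

*Proof.* For $w_0\in U'$ and $v_0\in U$, define an $H$-linear map
$$\pi:V\otimes W\to H\otimes H,\qquad\pi(u\otimes u')=\langle w_0,u\rangle\otimes\langle v_0,u'\rangle .$$
By (4), the left side of the required identity is $(F\rightharpoonup\pi(b))\,(v\otimes w)$, where $H\otimes H$ acts factorwise. So we need $F\rightharpoonup\pi(b)=1\otimes1$.

Let $N_m=\{z\in H\otimes H:J^m\rightharpoonup z=0\}$. The coalgebra automorphism $g\otimes h\mapsto g_{(1)}\otimes g_{(2)}h$ maps $H\otimes1$ onto $\Delta(H)$. Its transpose therefore maps $J=\Delta(H)^\perp$ onto the ideal generated by the variables $t^{(2)}$. Consequently
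$$N_m=\Delta(H)\,(1\otimes H_{<m}),$$
which is a finite $H$-module.

Let $w_0$ and $v_0$ range over finite generating sets of $U'$ and $U$. The resulting maps $\pi$ embed $V\otimes W$ in a finite direct sum of copies of $H\otimes H$. Since $M$ is infinite and $H$ is Noetherian, one of these maps satisfies $\pi(M)\not\subset N_m$ for every $m$. Fix that one.

Given $m$, choose $b\in M$ and $F_1\in J^m$ with $F_1\rightharpoonup\pi(b)\ne0$. By (1) for $\mathfrak d\oplus\mathfrak d$, some $F_2\in X_2$ sends this element to $1\otimes1$. Take $F=F_2F_1$. ∎

## 6. Proofs of Theorems B and A

### Proof of Theorem B

The converse assertion is Proposition 3.2. Let $L\subset\mathrm{gc}\,Z$ be infinite and irreducible, and let $R$ be the associative subalgebra it generates. By Theorem C, we may take $R=\mathcal A(U,U')$ and $Z=M(U,\Pi)$. We have $\mathfrak k\neq0$, since otherwise $R$ and $L$ would be finite.

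Regard $L\subset R\subset V\otimes W$. Let
$$\widehat R\subset R\oplus R^t\subset\mathrm{Cend}(V\oplus W)$$
be the associative subalgebra generated by the elements $(a,-a^t)$, $a\in L$. By (7), the subspace $L\subset V\otimes W\subset(V\oplus W)^{\otimes2}$ satisfies the hypothesis of Lemma 5.1 for these generators.

The algebra $\widehat R$ projects onto both $R$ and $R^t=\mathcal A(U',U)$, and both are simple. So either $\widehat R=R\oplus R^t$, or $\widehat R$ is the graph of an isomorphism.

**Case 1: $\widehat R=R\oplus R^t$.** Take $w_0,v_0$ from Lemma 5.2 for $M=L$. Given $v\in U$ and $w\in U'$, put $r=(v\otimes w_0,0)$ and $s=(0,w\otimes v_0)$. On $V\otimes W$ we have $\Omega_{r,s}=r\otimes s$.

Take $m$ from Lemma 5.1, and then $b,F$ from Lemma 5.2. We obtain
$$v\otimes w=\Omega_{r,s}(F)b\in L.$$
Hence $L=H(U\otimes U')$, which is the linear case.

**Case 2: there is an isomorphism $\theta:R\to R^t$ with $\theta(a)=-a^t$ for $a\in L$.**

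*Step 1: identifying $W$ with $V$.* Since $\theta$ preserves products,
$$\theta\circ(r_f\otimes1)=(\theta(r)_f\otimes1)\circ\theta\qquad(r\in R).$$
Fix $0\ne w\in U'$. Choose a linear form $\varphi$ on $V$ such that the map
$$j:U\to W,\qquad j(u)=(1\otimes\varphi)\,\theta(u\otimes w)$$
is nonzero. Then $jr_f=\theta(r)_fj$. By Proposition 3.2(1), $j$ is a bijection from $U$ onto $U'$.

For $\xi\in\mathfrak k$, equation (2) shows that $j^{-1}\xi j-\xi$ commutes with all $r_f$ on $U$. So it is a scalar $\chi(\xi)$, and $\chi$ is a character of $\mathfrak k$. After twisting by $\chi/2$, we may assume that $j$ is $K$-linear.

Then $j$ extends to an $H$-isomorphism $V\to W$. By (2), the extension still satisfies $jr_f=\theta(r)_fj$. Use it to identify $W$ with $V$ and $U'$ with $U$.

*Step 2: symmetry of the form.* The pairing is now a form $B$ on $V$. The opposite pairing is $B^\dagger(u,v)=\overline{B(v,u)}$. Let $\beta,\beta^\dagger:V\to V^*$ be the injective $H$-linear maps $u\mapsto B(u,\cdot)$ and $u\mapsto B^\dagger(u,\cdot)$.

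As spaces of tensors, $R$ and $R^t$ both equal $H(U\otimes U)$. The equality $r_f=\theta(r)_f$ says that
$$(1\otimes\beta)\,r=(1\otimes\beta^\dagger)\,\theta(r)\qquad(r\in R).$$
The second tensor factors of $H(U\otimes U)$ span $V$, so $\beta(V)=\beta^\dagger(V)$. Hence $\theta=1\otimes\gamma$, where $\gamma=(\beta^\dagger)^{-1}\beta$.

The anti-automorphism $\tau\theta$ of $R$ equals $-1$ on $L$. Its square is an automorphism fixing $L$, so it is the identity. But $(\tau\theta)^2=\gamma\otimes\gamma$. Thus $\gamma u\otimes\gamma u'=u\otimes u'$ for all $u,u'\in U$.

It follows that $\gamma=\varepsilon=\pm1$ on $U$, and hence on $V$. Therefore $B=\varepsilon B^\dagger$, and $\tau a=-\varepsilon a$ for all $a\in L$. That is, $L$ lies in the self-dual classical algebra $G=H(U\diamond U)$.

*Step 3: equality.* The subspace $L\subset V\otimes V$ is stable under all $D_a(f)$ with $a\in L$. Also $R^t=R$ inside $\mathrm{Cend}\,V$.

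Take $w_0,v_0$ from Lemma 5.2 for $M=L$. Given $v,w\in U$, put $r=v\otimes w_0\in R$ and $s=w\otimes v_0\in R^t$. Take $m$ from Lemma 5.1, and then $b,F$ from Lemma 5.2. Since $s_g\otimes r_f=\tau(r_f\otimes s_g)\tau$ and $\tau b=-\varepsilon b$,
$$L\ni\Omega_{r,s}(F)b=(1-\varepsilon\tau)\,(r\otimes s)(F)\,b=v\otimes w-\varepsilon\,w\otimes v .$$
Hence $L=G$. ∎

### Proof of Theorem A

Here $\mathfrak d=\Bbbk\partial$, so Theorem B gives $\mathfrak k=\mathfrak d$ and $\dim\Pi=1$. Thus $U$ is the space $\Bbbk[x]^N$, with $\partial$ acting as $x-c$ for some $c$. The map $u(x)\mapsto u(x+c)$ identifies $U$ with the standard module. It conjugates $A(x,y)$ to $A(x+c,y+c)$. So we may assume $c=0$.

Identify $U^*$ with polynomial row vectors. Then $v\otimes w$ is the matrix $v(x)w(y)$.

In the linear case, $U'$ is a submodule of rank $N$. It consists of all rows $w(y)P(y)$ for some $P$ with $\det P\ne0$. Hence $L=\mathrm{gc}_{N,P}$.

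In the self-dual case, $B(u,v)=u(-x)^TP(x)v(x)$, where $\det P\neq0$ and $P(-x)^T=\varepsilon P(x)$. The element $v\diamond w$ is
$$(A-\varepsilon A^*)P(y),\qquad A=v(x)w(-y)^T .$$
These matrices $A$ span $\mathrm{Mat}_N\Bbbk[x,y]$. Hence $L=\mathrm{oc}_{N,P}$ if $\varepsilon=1$, and $L=\mathrm{spc}_{N,P}$ if $\varepsilon=-1$. ∎

## 7. Structure and representations

### Proof of Theorem D

We first show that every finite $L$-module $Z$ has a finite filtration whose factors are trivial or irreducible. We use induction on the rank of $Z$ over the Ore domain $H$.

By (4), $L$ kills the torsion of any finite module, so we may assume that $Z$ is torsion-free. If $Z$ has a submodule of intermediate rank, apply the induction hypothesis to it and to the quotient.

Otherwise, every nonzero submodule has a torsion quotient. It therefore contains the submodule $Z_0$ spanned by all vectors $a_fu$. So $Z_0$ is trivial or irreducible, and $Z/Z_0$ is trivial.

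Now take $Z$ faithful, and let $N$ be the kernel of the action on the sum of the factors. Its operators lower the filtration, so $N$ is solvable. By Theorem B, $L/N$ is a subdirect product of a finite algebra $L_0$ and finitely many classical algebras.

If $G$ is simple, a subdirect product of $Q$ and $G$ either equals $Q\oplus G$ or projects isomorphically onto $Q$. By induction,
$$L/N\cong L_0\oplus G_1\oplus\dots\oplus G_k$$
with the $G_i$ classical. Since $L_0$ is Noetherian over $H$, it has a largest solvable ideal. The preimage of that ideal in $L$ is solvable and contains every solvable ideal. The quotient by it has the stated form.

Finally, a nontrivial module over a simple algebra is faithful. This gives the last assertion. ∎

### Proof of Theorem E

Let $G$ be classical, with data $\mathfrak k,U,U',V,W$. It generates $\mathcal A(U,U')$ as an associative algebra. Indeed, by Proposition 3.2(1) and density, $U\diamond U'$ generates $U\otimes U'$ under $S(G)\otimes1$.

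Let $Z_1$ be a finite irreducible $G$-module. It is faithful because $G$ is simple. Theorem B gives an isomorphism $\iota:G\to G_1$ onto a classical algebra with data $\mathfrak k_1,U_1,U_1',V_1,W_1$, such that $Z_1=M(U_1,\Pi_1)$.

Let $\widehat R$ be the associative algebra generated by $G$ acting on $V\oplus W\oplus V_1\oplus W_1$. It is a subdirect product of four simple algebras. Hence it is a direct sum of simple ideals, and exactly one ideal acts nontrivially on each of the four modules. Lemma 5.1 applies to the graph
$$\Gamma=\{b+\iota(b):b\in G\}\subset(V\otimes W)\oplus(V_1\otimes W_1).$$

Suppose the ideal acting on $V_1$ kills $V$ and $W$. Choose $r$ in that ideal, and $s$ in the ideal acting on $W_1$, acting as in Case 1 or Step 3 of §6 for $G_1$. Then $\Omega_{r,s}(F)$ kills $V\otimes W$. For suitable $F$ in an arbitrarily high power of $J$, it sends an element of $G_1$ to a nonzero $v\diamond w$. So $\Gamma$ meets $V_1\otimes W_1$ nontrivially, which is impossible for a graph.

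After exchanging $U$ and $U'$ if necessary, the same ideal therefore acts on $V$ and $V_1$. So $\iota$ extends to an isomorphism $\mathcal A(U,U')\to\mathcal A(U_1,U_1')$. As in Step 1 of §6, there is a bijection $j:U\to U_1$ intertwining the operators.

For $\xi\in\mathfrak k_1$, the map $\xi-j^{-1}\xi j:U\to V$ commutes with the operators, by (2). Its image lies in $U$ by Proposition 3.2(1). Thus $\xi U\subset U$, which in $V=\operatorname{Ind}U$ forces $\xi\in\mathfrak k$. By symmetry $\mathfrak k=\mathfrak k_1$.

As in Step 1, $j$ is $K$-linear up to a character of $\mathfrak k$. Absorbing that character into $\Pi_1$ gives $Z_1\cong M(U,\Pi)$. ∎
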